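\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ass}[thm]{Assumption}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\Z{\mathbb{Z}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\dlog}{dlog}

\title[Strong linkage of top-degree Galois cohomology]
{Strong linkage of top-degree Galois cohomology over finite and local fields}
\author{Claude}
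\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be the function field of a $d$-dimensional variety over a finite field, or of a $(d-1)$-dimensional variety over a non-archimedean local field, and let $n\geq1$. If $F$ has characteristic zero, suppose that $n$ is prime to the residue characteristic. We prove that any finitely many classes in $H^{d+1}(F,\Z/n(d))$ can be written as
\[(b_1,\dots,b_d)\cup\chi_j,\qquad \chi_j\in H^1(F,\Z/n),\]
with the same $b_1,\dots,b_d\in F^\times$, and we prove the corresponding statement for $K^M_{d+1}(F)/n$. In particular, every such class is a symbol. We assume neither the presence of roots of unity nor resolution of singularities.

It follows that a top-degree class of order $n$ is split by a cyclic extension of degree $n$, and that, in odd residue characteristic, finitely many $(d+1)$-fold Pfister forms over $F$ always have a common $d$-fold factor.
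\end{abstract}

\maketitle

\section{Introduction}

Over a global field every central simple algebra is cyclic, and finitely many algebras of the same exponent can be presented with one entry in common. For an arithmetic function field of higher dimension, the role of the Brauer group is taken by the Galois cohomology of top degree. We show that both statements persist in every dimension over finite fields, and also over local fields, apart from the wild case in mixed characteristic.

\subsection{Symbols with a common factor}
Let $K$ be a finite field or a non-archimedean local field. Put $R\coloneqq K$ in the first case, and let $R$ be the ring of integers of $K$ in the second. Let $k$ be the residue field of $R$, and let $p$ be its characteristic. Let $F/K$ be a finitely generated extension of positive transcendence degree, and set
\[d\coloneqq\trdeg(F/K)+\dim R.\]
For every prime $\ell\neq p$, the $\ell$-cohomological dimension of $F$ is $d+1$.

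\begin{thm}\label{main}
Let $n\geq1$ be an integer. If $F$ has characteristic zero, suppose that $p\nmid n$.
\begin{enumerate}
\item For all $\alpha_1,\dots,\alpha_r\in H^{d+1}(F,\Z/n(d))$, there exist $b_1,\dots,b_d\in F^\times$ and $\chi_1,\dots,\chi_r\in H^1(F,\Z/n)$ such that
\[\alpha_j=(b_1,\dots,b_d)\cup\chi_j\qquad(1\leq j\leq r).\]
\item For all $\xi_1,\dots,\xi_r\in K^M_{d+1}(F)/n$, there exist $b_1,\dots,b_d,a_1,\dots,a_r\in F^\times$ such that
\[\xi_j=\{b_1,\dots,b_d,a_j\}\qquad(1\leq j\leq r).\]
\end{enumerate}
\end{thm}

Let us compare Theorem~\ref{main} with earlier work.

\begin{enumerate}
\item For $d=1$ the field $F$ is global, and the theorem follows from class field theory. See Lenstra \cite{Len} for a stronger statement about $K_2$.

\item The case $r=1$ says that every top-degree class is a symbol. For $d=2$, when $n=\ell\neq p$ is prime and $F$ contains a primitive $\ell$-th root of unity, this is due to Parimala and Suresh, for $p$-adic curves \cite{PS10} and for surfaces over finite fields \cite{PS16}. These are the results closest to ours. For $n=2$ and arbitrary $d$, the case $r=1$ follows from the equality $u(F)=2^{d+1}$, which is given by Tsen--Lang theory in positive characteristic and by Leep \cite{Leep} over $p$-adic fields. We know of no published result for $d\geq3$ and an odd prime $\ell\neq p$.

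\item In the terminology of Becher and Gupta \cite{BG}, part (2) says that $K^M_{d+1}(F)$ is \emph{strongly linked} modulo $n$. They prove this property for $K_2$ of certain fields of cohomological dimension $2$. It does not follow from the $C_{d+1}$ property, even for $n=2$. Indeed, Chapman and Tignol \cite{CT} show that it fails for $K^M_m(\C(x_1,\dots,x_m))/2$ for every $m\geq2$.

\item Theorem~\ref{main} does not cover function fields over number fields, nor $p$-primary classes over $p$-adic fields. For curves, with $n$ prime and $\mu_n\subset K$, Suresh \cite{Sur} has shown that top-degree classes are symbols in both situations, provided that $K$ is not formally real. Our argument uses the theorem of Kerz and Saito on Kato's conjectures, which requires $n$ to be invertible on a proper model.
\end{enumerate}

\subsection{Applications to splitting fields and to Pfister forms}
For the period--index problem in degrees greater than $2$, we refer to Krashen \cite{Kra}. Dijols, Parimala, Sujatha and Ure \cite{DPSU} showed that period and index agree in top degree over semiglobal fields. Theorem~\ref{main} gives this equality for the fields $F$ above in all dimensions, and the splitting field may be taken cyclic.

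\begin{cor}\label{cor-cyclic}
Let $\alpha\in H^{d+1}(F,\Q/\Z(d))$ have order $n$. If $F$ has characteristic zero, suppose that $p\nmid n$. Then $\alpha$ vanishes over a cyclic extension of $F$ of degree $n$.
\end{cor}

\begin{cor}\label{cor-pfister}
Suppose that $p\neq2$. Then every finite family of $(d+1)$-fold Pfister forms over $F$ has a common $d$-fold Pfister factor.
\end{cor}

\subsection{A divisibility criterion and the choice of the common factor}
The substance of Theorem~\ref{main} is the case $p\nmid n$, whose proof has two parts.

The first is a criterion for a class $\alpha$ to be divisible by a given symbol $(b_1,\dots,b_d)$. Suppose that the ramification of $\alpha$ and of the $b_i$ lies in a normal crossings divisor on a regular projective model. Theorem~\ref{divisibility} shows that the only obstructions are at the finitely many points where $d$ components meet. We construct the missing entry on each one-dimensional stratum, where the Chebotarev density theorem allows us to place all of its new ramification at \emph{one} closed point. The reciprocity law then forces the residue at that point to vanish, and Bertini's theorem extends the construction to the whole model.

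The general plan of matching residues and concluding by a cohomological Hasse principle is that of \cite{PS10,PS16}, which builds on work of Saltman \cite{Sal}. The use of a single auxiliary prime is classical. We remove the hypothesis on roots of unity through the surjectivity of corestriction in top degree. For Abel--Jacobi maps, the realization of a class at one point and descent by corestriction are used by Scavia and Suzuki \cite[Corollary~3.5, Lemma~2.2]{SS}.

The second part is the choice of $b_1,\dots,b_d$. A regular model is only available after an alteration, whereas the $b_i$ must lie in $F$ if divisibility is to descend. In Proposition~\ref{generators} we construct, without using any model, $d$ elements of $F$ whose values generate the relevant subgroups of the value groups, up to a multiple prime to $n$, for all the valuations which can obstruct divisibility.

\subsection{Organization of the paper}
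Section~\ref{sec:residues} computes iterated residues of symbols and derives a vanishing criterion from the theorem of Kerz and Saito. The divisibility criterion is proved in Section~\ref{sec:divisibility}, and the common factor is constructed in Section~\ref{sec:values}. Section~\ref{sec:proof} contains the proof of Theorem~\ref{main}, and Section~\ref{sec:consequences} that of the two corollaries.

\subsection*{Notation}
We keep $K$, $R$, $k$ and $p$ as above. For $m\geq1$, we let $k_m/k$ be the extension of degree $m$, and we let $R_m$ be the finite \'etale local $R$-algebra with residue field $k_m$. The function field of an integral scheme $Y$ is denoted by $\kappa(Y)$.

If $n$ is invertible in a field $E$, we put $\Z/n(i)\coloneqq\mu_n^{\otimes i}$. If $E$ has characteristic $p$, we put $\Z/p^s(i)\coloneqq W_s\Omega^i_{\log}[-i]$, and we define $\Z/n(i)$ in general as the sum of its primary parts. For $g_1,\dots,g_i\in E^\times$, the image of the Milnor symbol $\{g_1,\dots,g_i\}$ in $H^i(E,\Z/n(i))$ is written $(g_1,\dots,g_i)$. For $n$ invertible in $E$, the norm residue theorem \cite{Voe} states that this gives an isomorphism $K^M_i(E)/n\simeq H^i(E,\Z/n(i))$.

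With coefficients prime to the characteristic, the corestriction of a finite extension is that of its separable part multiplied by the inseparable degree. It satisfies the projection formula.

\section{Iterated residues}\label{sec:residues}

In this section and in the next one we work under the following hypothesis.

\begin{ass}\label{roots}
The integer $n$ is prime to $p$, and $R$ contains a primitive $n$-th root of unity and an $n$-th root of $-1$.
\end{ass}

We identify $\mu_n$ with $\Z/n$. For every field $E$ which is an $R$-algebra, we abbreviate $H^i(E,\Z/n)$ to $H^i(E)$. Since $(g,g)=(g,-1)=0$, symbols are multilinear and alternating. The residue at a discrete valuation with uniformizer $t$ is normalized so that, for units $u_j$,
\[\partial(t,u_2,\dots,u_i)=(\bar u_2,\dots,\bar u_i),\qquad \partial(u_1,\dots,u_i)=0.\]

\subsection{Regular pairs and their nodes}
A \emph{regular pair} $(X,D)$ consists of a connected regular scheme $X$, projective and flat over $R$, of dimension $d>\dim R$, and of a strict normal crossings divisor $D\subset X$. If $\dim R=1$, we require the support of $D$ to contain the closed fiber. Every closed point of $X$ lies over $\Spec k$ and has codimension $d$.

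A \emph{stratum} of codimension $j$ is a connected component of the intersection of $j$ distinct irreducible components of $D$. For $j=0$ this is $X$ itself. A stratum is \emph{vertical} if it lies over $\Spec k$, in which case it is smooth and projective over $k$. The other strata are regular, projective and flat over $R$. The smallest stratum through any closed point of $X$ is vertical. A \emph{node} is a stratum of codimension $d$.

Let $E\coloneqq\kappa(X)$. We denote by $G(X,D)\subset E^\times$ the group of functions whose order along every prime divisor not contained in $D$ is divisible by $n$. We denote by
\[S(X,D)\subset H^{d+1}(E)\]
the subgroup generated by symbols with entries in $G(X,D)$.

Let $D_1,\dots,D_j$ be distinct components of $D$, and let $Y$ be a connected component of their intersection. Taking residues successively along the components of $D_1$, $D_1\cap D_2,\dots$ which contain $Y$, we obtain a homomorphism
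\[\partial_Y\colon H^{d+1}(E)\longrightarrow H^{d+1-j}(\kappa(Y)).\]
The ordering of $D_1,\dots,D_j$ is left implicit in this notation.

Let $y\in X$, and let $t_1,\dots,t_j$ be local equations for the components of $D$ through $y$. As $\mathcal O_{X,y}$ is factorial, every $g\in G(X,D)$ can be written as
\begin{equation}\label{local-form}
g=u\,t^w h^n,\qquad u\in\mathcal O_{X,y}^\times,\quad w\in\Z^j,\quad h\in E^\times,
\end{equation}
where $t^w=t_1^{w_1}\cdots t_j^{w_j}$.

\begin{lem}\label{residues}
Let $(X,D)$ be a regular pair.
\begin{enumerate}
\item Let $Y$ be a stratum contained in exactly $j$ components of $D$, and let $y\in Y$ be a point of codimension $1$ lying on no further component. Then $\partial_Y\beta$ is unramified at $y$ for every $\beta\in S(X,D)$.
\item Let $x$ be a node, and let $g_0,\dots,g_d\in G(X,D)$. Write $g_i=u_it^{w(i)}h_i^n$ at $x$, as in \eqref{local-form}. Then
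\begin{equation}\label{node-formula}
\partial_x(g_0,\dots,g_d)=\sum_{i=0}^d(-1)^{d-i}\det\bigl(w(0),\dots,\widehat{w(i)},\dots,w(d)\bigr)\cdot(u_i(x))
\end{equation}
in $H^1(\kappa(x))$. In particular, reordering the components through $x$ multiplies the restriction of $\partial_x$ to $S(X,D)$ by the sign of the permutation.
\end{enumerate}
\end{lem}

\begin{proof}
Substitute \eqref{local-form} into a symbol and expand. We obtain a sum of symbols whose entries are distinct elements among the $t_i$ and units of the local ring. If some $t_i$ is absent from such a symbol, then all the remaining entries are units at the $i$-th step of the iterated residue, which therefore vanishes. If all the $t_i$ are present, the iterated residue is, up to sign, the symbol formed by the restrictions of the units. This proves (1). At a node, the terms of the second kind contain exactly one unit, and collecting them gives \eqref{node-formula}.
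\end{proof}

\subsection{A vanishing criterion}
We use the following case of the conjectures of Kato \cite{Kato}.

\begin{thm}[{Kerz--Saito \cite[Theorem~8.1]{KS}}]\label{kerz-saito}
Let $Y$ be a connected regular projective $R$-scheme of dimension $a\geq1$, and let $n$ be prime to $p$. Then the residue map
\[H^{a+1}(\kappa(Y),\Z/n(a))\longrightarrow\bigoplus_{y\in Y^{(1)}}H^a(\kappa(y),\Z/n(a-1))\]
is injective.
\end{thm}

Such a scheme $Y$ is either smooth over $k$ or flat over the ring of integers of a local field, and the statement is the vanishing of its top Kato homology group.

\begin{cor}\label{vanishing}
Let $(X,D)$ be a regular pair, and let $\beta\in S(X,D)$. If $\partial_x\beta=0$ for every node $x$, then $\beta=0$.
\end{cor}

\begin{proof}
We show by induction on $\dim Y$ that $\partial_Y\beta=0$ for every stratum $Y$ and every ordering. For $\dim Y=0$ this is the hypothesis, in view of Lemma~\ref{residues}(2). Suppose that $\dim Y\geq1$, and let $y\in Y^{(1)}$. If $y$ is the generic point of a stratum $Y'$, the residue of $\partial_Y\beta$ at $y$ is $\partial_{Y'}\beta=0$. Otherwise this residue vanishes by Lemma~\ref{residues}(1). Hence $\partial_Y\beta=0$ by Theorem~\ref{kerz-saito}. The case $Y=X$ is the assertion.
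\end{proof}

\section{A criterion for divisibility by a symbol}\label{sec:divisibility}

\subsection{Sections with a single zero}
We recall a form of Dirichlet's theorem for curves.

\begin{lem}\label{one-point}
Let $C$ be a smooth projective connected curve over a finite field, and let $T\subset C$ be a finite reduced subscheme. For every line bundle $M$ on $C$ of sufficiently large degree and every trivialization $\epsilon$ of $M|_T$, there exists $s\in H^0(C,M)$ such that $s|_T=\epsilon$ and $\dv(s)$ is a single closed point with multiplicity one.
\end{lem}

\begin{proof}
We regard $C$ as a geometrically connected curve over its field of constants, of cardinality $q$. Let $\Pic(C,T)$ be the group of isomorphism classes of pairs $(M,\epsilon)$. Its degree-zero subgroup $J$ is finite. The choice of a class of degree $1$ gives a decomposition $\Pic(C,T)=\Z\oplus J$. By class field theory, the projection to $J$ defines a geometrically connected Galois cover of $C\setminus T$ with group $J$. The Frobenius element of a closed point $P\notin T$ is the projection of the class of $(\mathcal O_C(P),1)$.

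By the Chebotarev density theorem \cite[Theorem~9.13B]{Ros}, the number of closed points of degree $e$ with a prescribed Frobenius element is $q^e/(e|J|)+O(q^{e/2})$. Thus, if $\deg M$ is large, there is a point $P\notin T$ with $(\mathcal O_C(P),1)\simeq(M,\epsilon)$. We take for $s$ the image of the section $1$.
\end{proof}

\subsection{The criterion}
Let $(X,D)$ be a regular pair, and let $b=(b_1,\dots,b_d)$ be a tuple of units on $X\setminus D$. For a node $x$ lying on the components $D_1,\dots,D_d$, we put
\[\delta_x(b)\coloneqq\det(\ord_{D_j}b_i)_{1\leq i,j\leq d}\in\Z.\]

\begin{thm}\label{divisibility}
Suppose that Assumption~\ref{roots} holds. Let $E=\kappa(X)$, and let $\alpha\in S(X,D)$ be such that
\begin{equation}\label{node-condition}
\partial_x\alpha\in\delta_x(b)\cdot H^1(\kappa(x))\qquad\text{for every node $x$.}
\end{equation}
Then $\alpha\in(b_1,\dots,b_d)\cup H^1(E)$.
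\end{thm}

\begin{proof}
If there are no nodes, then $\alpha=0$ by Corollary~\ref{vanishing}. We therefore assume that there is a node. Let $Z\subset X$ be the reduced union of the vertical strata of dimension $1$. Since $d>\dim R$, every node lies on $Z$. A one-dimensional stratum which is not vertical is the spectrum of a discrete valuation ring finite over $R$. Its only closed point lies on a vertical component of $D$, and so is a node.

Let $A$ be a very ample line bundle on $X$ over $R$, and let $L$ be a power of $A$. We take this power so large that:
\begin{itemize}
\item[--] Lemma~\ref{one-point} applies to $L^n|_C$ for every component $C$ of $Z$, with $T$ the set of nodes on $C$;
\item[--] $H^1(X,\mathcal I_Z\otimes L^n)=0$;
\item[--] $\mathcal I_Z\otimes L^n\otimes A^{-1}$ is generated by its global sections.
\end{itemize}

\smallskip\noindent\emph{Step 1: a section on $Z$.}
For every node $x$, use \eqref{node-condition} to choose $c_x\in\kappa(x)^\times$ with $\partial_x\alpha=\delta_x(b)\cdot(c_x)$. This equality does not depend on the ordering of the components through $x$. Choose also a generator $\lambda_x$ of $L\otimes\kappa(x)$. By Lemma~\ref{one-point}, on every component $C$ of $Z$ there is a section $s_C$ of $L^n|_C$ such that
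\[s_C(x)=c_x\lambda_x^n\quad\text{for every node $x\in C$},\qquad \dv(s_C)=P_C,\]
where $P_C$ is a closed point. It is not a node.

The $s_C$ glue to a section of $L^n|_Z$. Indeed, two components of $Z$ can only meet at a node. There, in terms of local equations $t_1,\dots,t_d$ for the components of $D$, the components of $Z$ are some of the axes $C_i=V(t_j:j\neq i)$. Functions $\varphi_i$ on these axes with the same value at the node can be written as $\varphi_i=(c+t_i\psi_i)|_{C_i}$, with $c$ and $\psi_i$ in the local ring of $X$. Then $c+\sum_it_i\psi_i$ restricts to $\varphi_i$ on each $C_i$. Let $s_0\in H^0(X,L^n)$ be a lift of the glued section.

\smallskip\noindent\emph{Step 2: transversality.}
Let $\sigma_1,\dots,\sigma_N\in H^0(X,\mathcal I_Z\otimes L^n)$ be the products of a finite set of generators of $\mathcal I_Z\otimes L^n\otimes A^{-1}$ with the coordinates of a projective embedding given by $A$. For every vertical stratum $Y$, the $\sigma_i$ span the $1$-jets of $L^n|_Y$ at each geometric point of $Y\setminus Z$. By the usual dimension count, there is a dense open subset $U\subset\mathbb A^N_k$ such that, for $(e_i)\in U(\bar k)$, the zero scheme of $s_0+\sum_ie_i\sigma_i$ on $(Y\setminus Z)_{\bar k}$ is a smooth divisor for every such $Y$.

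Choose a prime $m$ which divides neither $n$ nor any of the degrees $[\kappa(P_C):k]$, and which is so large that $U(k_m)\neq\emptyset$. We use a prime to denote base change from $R$ to $R_m$. Each $P_C$ has a single preimage $P_C'$, and so $X'$ and the curves $C'$ are connected. Lift a point of $U(k_m)$ to $(e_i)\in R_m^N$, and put
\[s\coloneqq s_0+\sum_ie_i\sigma_i\in H^0(X',L^n),\qquad D^+\coloneqq D'+\dv(s).\]

We claim that $(X',D^+)$ is a regular pair. Let $y$ be a closed point of $\dv(s)$, and let $Y$ be the smallest stratum of $D'$ through $y$. It suffices to see that $s|_Y$ vanishes to order one at $y$. If $y\notin Z'$, this holds by the choice of $U$, because $Y$ is vertical. If $y\in Z'$, then $y=P_C'$ and $Y=C'$ for some $C$, and it holds by the choice of $s_C$. This proves the claim. By the description of the one-dimensional strata above, the nodes of $D^+$ are the nodes of $D'$ and the points $P'_C$.

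\smallskip\noindent\emph{Step 3: the residues.}
Let $E'\coloneqq\kappa(X')$, let $\tau$ be a non-zero rational section of $L$, and put $a\coloneqq s/\tau^n$. Then $a\in G(X',D^+)$, and hence
\[\beta\coloneqq\alpha_{E'}-(b_1,\dots,b_d,a)\in S(X',D^+).\]
Let $x'$ be a node of $D'$, lying over the node $x$ of $D$. Up to an $n$-th power, $a$ is a unit at $x'$ with value $c_x$. Residues commute with \'etale base change, so \eqref{node-formula} gives
\[\partial_{x'}\beta=\delta_x(b)\cdot(c_x)-\delta_x(b)\cdot(c_x)=0.\]

Now let $C$ be a component of $Z$, and consider
\[\partial_{C'}\beta\in H^2(\kappa(C'))\simeq\Br(\kappa(C'))[n].\]
We have just seen that this class is unramified at the nodes of $D'$. By Lemma~\ref{residues}(1) for $(X',D^+)$, it is unramified at all the other closed points of $C'$ except possibly $P'_C$. The local invariants of a Brauer class over the global field $\kappa(C')$ add up to zero, so the class is unramified at $P'_C$ as well.

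Thus the residues of $\beta$ vanish at all the nodes of $D^+$, and $\beta=0$ by Corollary~\ref{vanishing}. Applying corestriction, we get
\[m\alpha=(b_1,\dots,b_d)\cup\Cor_{E'/E}(a).\]
Since $m$ is prime to $n$, the theorem follows.
\end{proof}

\section{Simultaneous generators of value groups}\label{sec:values}

We no longer impose Assumption~\ref{roots}. Let $F$ and $d$ be as in the introduction, and suppose that $K$ is algebraically closed in $F$. Then $F_h\coloneqq F\otimes_RR_h$ is a cyclic field extension of $F$ for every $h\geq1$. In this section a \emph{valuation} is a Krull valuation, of any rank, whose valuation ring dominates $R$. Its restriction to $K$ is trivial if $K$ is finite, and is the usual valuation if $K$ is local.

\begin{prop}\label{generators}
Let $h,n\geq1$, and let $f_1,\dots,f_N\in F_h^\times$. There exist $b_1,\dots,b_d\in F^\times$ and an integer $M$ prime to $n$ with the following property. For every valuation $v$ of $F_h$ such that $v(f_1),\dots,v(f_N)$ generate a group of rank at least $d$, we have
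\[M\,v(f_j)\in\Z v(b_1)+\dots+\Z v(b_d)\qquad(1\leq j\leq N).\]
\end{prop}

We are free to enlarge the family $(f_j)$. We therefore suppose that the $f_j$ are distinct, that they are permuted by $\Gal(F_h/F)$, and that one of them is a uniformizer $\pi$ of $K$ if $K$ is local. For a valuation $v$ of $F_h$, put $\Gamma_v\coloneqq\sum_j\Z v(f_j)$. Let $\mathcal V$ be the set of those $v$ for which $\Gamma_v$ has rank at least $d$. We may suppose that $\mathcal V$ is not empty.

\subsection{Finiteness properties}
The argument for part (2) of the next lemma is familiar from the work of Bieri and Groves \cite{BiG}.

\begin{lem}\label{finiteness}
\begin{enumerate}
\item For every $v\in\mathcal V$, the group $\Gamma_v$ has rank $d$. The residue fields of the $v\in\mathcal V$ are finite extensions of $k$ of bounded degree.
\item Let $g_1,\dots,g_e\in F_h^\times$. There exist finitely many subspaces $\Lambda\subset\Q^e$ of dimension at most $d$ such that, for every $v\in\mathcal V$, the vector $(v(g_1),\dots,v(g_e))$ belongs to $\Lambda\otimes_{\Z}\Gamma_v$ for one of them.
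\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $v\in\mathcal V$, and let $z$ be a maximal subfamily of $(f_j)$ whose values are $\Q$-linearly independent modulo $\Q\,v(K^\times)$. The non-zero terms of a polynomial in $z$ with coefficients in $K$ have pairwise distinct values. It follows that $z$ is algebraically independent over $K$, and that the residue field of $v$ on $K(z)$ is $k$. The rank of $\Gamma_v$ is the number of elements of $z$ plus $\dim R$. Therefore this rank is $d$, and $z$ is a transcendence basis. The residue field of $v$ has degree at most $[F_h:K(z)]$ over $k$, and there are only finitely many possibilities for $z$.

(2) Fix such a $z$. For each $g=g_i$, fix a non-trivial relation $\sum_{\mu,a}c_{\mu,a}z^\mu g^a=0$ with coefficients in $K$. For every $v$ associated with $z$ as in (1), two distinct non-zero terms of this relation have the same value. Their exponents $a$ and $a'$ are different, by the choice of $z$. Hence
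\[(a-a')\,v(g)=v(c_{\mu',a'}/c_{\mu,a})+v(z^{\mu'-\mu}).\]
So $v(g)$ is given by one of finitely many rational linear forms in $d$ elements of $\Gamma_v$, namely the values of the members of $z$ and, if $K$ is local, $v(\pi)$. We obtain finitely many linear maps $\Q^d\to\Q^e$, and we take for the $\Lambda$ their images.
\end{proof}

\begin{lem}\label{minima}
Let $T\subset F_h^\times$ be a non-empty finite set which is stable under $\Gal(F_h/F)$. For every sufficiently large prime $m$, there exists $g\in F^\times$ such that
\[v(g)=m\min_{t\in T}v(t)\qquad\text{for every $v\in\mathcal V$.}\]
\end{lem}

\begin{proof}
Put $e\coloneqq|T|$. Let $W\subset R_h^T$ be the $R$-module of families $(c_t)$ such that $c_{\sigma t}=\sigma(c_t)$ for all $\sigma\in\Gal(F_h/F)$. By Galois descent, $W$ is free of rank $e$, and a basis $(c_{1,t}),\dots,(c_{e,t})$ of $W$ forms a matrix in $\operatorname{GL}_e(R_h)$. The elements $y_i\coloneqq\sum_tc_{i,t}\,t$ belong to $F$, and
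\[\min_iv(y_i)=\min_{t\in T}v(t)\qquad(v\in\mathcal V).\]

Let $m\geq e$ be a prime larger than the bound in Lemma~\ref{finiteness}(1). Choose $\omega_1,\dots,\omega_e\in R_m$ whose reductions are linearly independent over $k$, and consider the form of degree $m$
\[\Phi\coloneqq N_{R_m/R}(\omega_1Y_1+\dots+\omega_eY_e)\in R[Y_1,\dots,Y_e].\]
If $k'$ is the residue field of some $v\in\mathcal V$, then $k_m\otimes_kk'$ is a field, in which the reductions of the $\omega_i$ are linearly independent over $k'$. Thus $\Phi$ has no non-trivial zero over $k'$. Dividing by a $y_i$ of minimal value, we see that $g\coloneqq\Phi(y_1,\dots,y_e)$ satisfies $v(g)=m\min_iv(y_i)$.
\end{proof}

\subsection{Piecewise linear coordinates}
Let $\mathcal P_N$ be the set of functions $\RR^N\to\RR$ of the form
\begin{equation}\label{difference}
z\longmapsto\min_{\mu\in P}\langle\mu,z\rangle-\min_{\mu\in Q}\langle\mu,z\rangle,
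\end{equation}
where $P,Q\subset\Z^N$ are finite and non-empty. This set is closed under sums and differences. It is closed under minima because $\min(\varphi-\psi,\varphi'-\psi')=\min(\varphi+\psi',\varphi'+\psi)-(\psi+\psi')$, and hence also under maxima.

\begin{lem}\label{coordinates}
Let $\Lambda_1,\dots,\Lambda_s\subset\RR^N$ be rational subspaces of dimension at most $d$. There exist $\beta_1,\dots,\beta_d\in\mathcal P_N$ such that, for every $z=(z_1,\dots,z_N)$ in $\bigcup_i\Lambda_i$,
\[\Z\beta_1(z)+\dots+\Z\beta_d(z)=\Z z_1+\dots+\Z z_N.\]
\end{lem}

\begin{proof}
Cut $\RR^N$ by the coordinate hyperplanes and by rational hyperplanes defining the $\Lambda_i$. Refine the resulting complete fan to a smooth fan $\Sigma$; see \cite[Theorem~11.1.9]{CLS}. Each $\Lambda_i$ is a union of cones of $\Sigma$. For a ray $\rho$ of $\Sigma$, let $e_\rho$ be its primitive generator. Let $\lambda_\rho$ be the function which is linear on each cone, equal to $1$ at $e_\rho$, and zero on the other rays.

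We have $\lambda_\rho\in\mathcal P_N$. Indeed, the linear pieces of $\lambda_\rho$ are integral because $\Sigma$ is smooth. Let $\psi\coloneqq-\sum_H|l_H|$, where $H$ runs over the hyperplanes spanned by cones of codimension one and $l_H$ is an integral equation of $H$. For a large integer $c$, both $\lambda_\rho+c\psi$ and $c\psi$ are concave. Each is then the minimum of its linear pieces, and $\lambda_\rho$ is their difference.

Let $\beta_i(z)$ be the $i$-th largest member of the list consisting of the numbers $\lambda_\rho(z)$ and of $d$ zeros. The function $\beta_i$ is obtained from the $\lambda_\rho$ and $0$ by minima and maxima, so it lies in $\mathcal P_N$. A point $z\in\bigcup_i\Lambda_i$ lies in a cone of dimension at most $d$. Hence the $\beta_i(z)$ are the non-zero numbers among the $\lambda_\rho(z)$, completed by zeros. We have $z=\sum_\rho\lambda_\rho(z)e_\rho$, and the $e_\rho$ which occur form part of a basis of $\Z^N$. The conclusion follows.
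\end{proof}

\begin{proof}[Proof of Proposition~\ref{generators}]
For $1\leq j\leq N$, let $T_j$ be the set of products of $j$ distinct members of the family $f_1,\dots,f_N$. It is stable under $\Gal(F_h/F)$. By Lemma~\ref{minima}, there exist a prime $m\nmid n$ and $g_1,\dots,g_N\in F^\times$ such that, for all $v\in\mathcal V$, the value $v(g_j)$ is $m$ times the sum of the $j$ smallest among $v(f_1),\dots,v(f_N)$. Taking successive differences, we obtain
\begin{equation}\label{first-step}
\Z v(g_1)+\dots+\Z v(g_N)=m\Gamma_v\qquad(v\in\mathcal V).
\end{equation}

Apply Lemma~\ref{finiteness}(2) to $g_1,\dots,g_N$, and then Lemma~\ref{coordinates} to the real spans of the resulting subspaces. Write $\beta_i$ in the form \eqref{difference}, with sets $P_i$ and $Q_i$. For $\mu\in\Z^N$, put $g^\mu\coloneqq\prod_jg_j^{\mu_j}\in F^\times$. By Lemma~\ref{minima}, there exist a prime $m'\nmid n$ and $b_1,\dots,b_d\in F^\times$ such that
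\[v(b_i)=m'\Bigl(\min_{\mu\in P_i}v(g^\mu)-\min_{\mu\in Q_i}v(g^\mu)\Bigr)\qquad(v\in\mathcal V).\]

Fix $v\in\mathcal V$. There is an injective homomorphism $\phi\colon\Gamma_v\to\RR$ which preserves the order among the finitely many elements $v(g^\mu)$ appearing above. Indeed, the convex hull of finitely many positive elements of $\Gamma_v$ does not contain $0$. The homomorphisms which are positive on them therefore form a non-empty open subset of $\operatorname{Hom}(\Gamma_v,\RR)$, and this subset contains an injective one. Put $z\coloneqq(\phi(v(g_j)))_j$. Then $z$ lies in one of our subspaces, and $\phi(v(b_i))=m'\beta_i(z)$. By Lemma~\ref{coordinates}, \eqref{first-step} and the injectivity of $\phi$, we conclude that
\[\Z v(b_1)+\dots+\Z v(b_d)=mm'\,\Gamma_v.\]
We may thus take $M\coloneqq mm'$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

\subsection{The prime-to-\texorpdfstring{$p$}{p} case}
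We use Gabber's refinement of de Jong's theorem \cite[Theorems~2.1 and~2.4]{IT} in the following form. Let $X_0$ be an integral scheme, projective and flat over $R$, let $W\subsetneq X_0$ be a closed subset, and let $\ell\neq p$ be a prime. Then there is a projective alteration $X\to X_0$ of degree prime to $\ell$, with $X$ connected and regular, such that the inverse image of $W$ is contained in a strict normal crossings divisor.

\begin{thm}\label{tame}
Let $n$ be prime to $p$, let $i\in\Z$, and let $\alpha_1,\dots,\alpha_r\in H^{d+1}(F,\Z/n(d+i))$. There exist $b_1,\dots,b_d\in F^\times$ such that
\[\alpha_j\in(b_1,\dots,b_d)\cup H^1(F,\Z/n(i))\qquad(1\leq j\leq r).\]
\end{thm}

\begin{proof}
Replacing $K$ by its algebraic closure in $F$, we may suppose that we are in the situation of Section~\ref{sec:values}. Choose $h$ such that $R_h$ satisfies Assumption~\ref{roots}. For every prime $\ell\mid n$ we have $\operatorname{cd}_\ell(F)\leq d+1$; see \cite[II, \S4]{Ser}. The corestriction from $F_h$ to $F$ is induced by a surjection of Galois modules, so it is surjective in degree $d+1$. We may therefore write
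\[\alpha_j=\Cor_{F_h/F}(\alpha_j'),\qquad \alpha'_j\in H^{d+1}(F_h),\]
where we have trivialized the Tate twists over $F_h$. By the norm residue theorem, there exist $f_1,\dots,f_N\in F_h^\times$ such that every $\alpha'_j$ is a sum of symbols with entries among the $f_a$. Let $b_1,\dots,b_d\in F^\times$ and $M$ be given by Proposition~\ref{generators}. Since the $b_a$ lie in $F$, the projection formula reduces us to showing that each $\alpha_j'$ vanishes in the $\Z/n$-module
\[\mathcal Q\coloneqq H^{d+1}(F_h)\big/\bigl((b_1,\dots,b_d)\cup H^1(F_h)\bigr).\]

Let $\ell$ be a prime dividing $n$. Apply Gabber's theorem to a projective flat $R_h$-model of $F_h$. We take for $W$ a proper closed subset outside which all the $f_a$ and $b_a$ are units, and which contains the closed fiber if $K$ is local. This gives a regular pair $(X,D)$ over $R_h$ whose function field $E$ has degree prime to $\ell$ over $F_h$, and such that all the $f_a$ and $b_a$ are units on $X\setminus D$. In particular $(\alpha_j')_E\in S(X,D)$.

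We verify \eqref{node-condition}. Let $x$ be a node, lying on $D_1,\dots,D_d$. The corresponding flag of strata defines a valuation $v$ of $E$ which dominates $\mathcal O_{X,x}$ and takes values in $\Z^d$, ordered lexicographically. For every unit $g$ on $X\setminus D$, we have
\[v(g)=(\ord_{D_1}g,\dots,\ord_{D_d}g).\]
By \eqref{node-formula}, the class $\partial_x(\alpha'_j)_E$ lies in the sum of the groups $\Delta\cdot H^1(\kappa(x))$, where $\Delta$ runs over the determinants of $d$-tuples of the vectors $v(f_1),\dots,v(f_N)$. If all the $\Delta$ vanish, there is nothing to check. Otherwise Proposition~\ref{generators} applies to the restriction of $v$ to $F_h$, and it shows that $\delta_x(b)$ divides every $M^d\Delta$. As $M$ is prime to $n$, this proves \eqref{node-condition}.

By Theorem~\ref{divisibility}, we have $(\alpha_j')_E\in(b_1,\dots,b_d)\cup H^1(E)$. Taking corestriction, we find that $[E:F_h]\,\alpha_j'$ vanishes in $\mathcal Q$. So the order of $\alpha'_j$ in $\mathcal Q$ divides $n$ and is prime to every $\ell\mid n$. Hence $\alpha_j'$ vanishes in $\mathcal Q$.
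\end{proof}

\subsection{The \texorpdfstring{$p$}{p}-primary case}
Suppose that $F$ has characteristic $p$. Then $[F:F^p]=p^d$. The following lemma is standard, and we include a proof for completeness.

\begin{lem}\label{wild}
Let $c_1,\dots,c_d$ be a $p$-basis of $F$. For every $s\geq1$, cup product with $(c_1,\dots,c_d)$ is a surjection
\[H^1(F,\Z/p^s)\longrightarrow H^{d+1}(F,\Z/p^s(d))=H^1(F,W_s\Omega^d_{\log}).\]
\end{lem}

\begin{proof}
Up to sign, the map is induced by the morphism of sheaves $\Z/p^s\to W_s\Omega^d_{\log}$ which sends $1$ to $\omega\coloneqq\dlog[c_1]\cdots\dlog[c_d]$.

Let $s=1$. Multiplication by $\omega$ maps the Artin--Schreier sequence to the exact sequence
\[0\longrightarrow\Omega^d_{\log}\longrightarrow\Omega^d\xrightarrow{\ C^{-1}-1\ }\Omega^d/d\Omega^{d-1}\longrightarrow0.\]
The latter exhibits $H^1(F,\Omega^d_{\log})$ as a quotient of $\Omega^d_F/d\Omega_F^{d-1}$. Since $\Omega^d_F=F\omega$, the assertion follows.

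For $s>1$, the sequence $0\to\Z/p^{s-1}\to\Z/p^s\to\Z/p\to0$ maps to the exact sequence
\[0\longrightarrow W_{s-1}\Omega^d_{\log}\longrightarrow W_s\Omega^d_{\log}\longrightarrow\Omega^d_{\log}\longrightarrow0\]
of \cite[Lemme~3]{CSS}. The map $H^1(F,\Z/p^s)\to H^1(F,\Z/p)$ is surjective, because $\operatorname{cd}_p(F)\leq1$. A diagram chase and induction on $s$ finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Write $n=p^sn'$ with $p\nmid n'$. If $s=0$, part (1) is Theorem~\ref{tame} for $i=0$. Part (2) is Theorem~\ref{tame} for $i=1$, combined with the norm residue theorem and Kummer theory.

Suppose that $s\geq1$, so that $F$ has characteristic $p$. Choose an integer $e$ with $e\equiv1\pmod{n'}$ and $e\equiv0\pmod{p^s}$.

(1) Let $b_1',\dots,b'_d$ be given by Theorem~\ref{tame} for the prime-to-$p$ components of the $\alpha_j$, and let $c_1,\dots,c_d$ be a $p$-basis of $F$. Put $b_i\coloneqq(b_i')^ec_i^{1-e}$. Then $(b_1,\dots,b_d)$ reduces to $(b'_1,\dots,b'_d)$ modulo $n'$, and to $(c_1,\dots,c_d)$ modulo $p^s$. Theorem~\ref{tame} and Lemma~\ref{wild} provide the two components of the required character $\chi_j$.

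(2) By the Bloch--Kato--Gabber theorem \cite[Theorem~2.1]{BK}, the group $K^M_{d+1}(F)/p$ embeds in $\Omega_F^{d+1}=0$. Thus $K^M_{d+1}(F)/n=K^M_{d+1}(F)/n'$, and we are back in the case $s=0$.
\end{proof}

\section{Consequences of Theorem \ref{main}}\label{sec:consequences}

\begin{proof}[Proof of Corollary~\ref{cor-cyclic}]
Since $n\alpha=0$, the class $\alpha$ comes from $H^{d+1}(F,\Z/n(d))$. By Theorem~\ref{main}(1), it is the image of $(b_1,\dots,b_d)\cup\chi$ for some $\chi\in H^1(F,\Z/n)$. The cyclic extension cut out by $\chi$ splits $\alpha$, and its degree divides $n$. By restriction and corestriction this degree annihilates $\alpha$, so it is equal to $n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-pfister}]
Let $\varphi_1,\dots,\varphi_r$ be $(d+1)$-fold Pfister forms. By Theorem~\ref{main}(2), their symbols in $K^M_{d+1}(F)/2$ can be written as $\{b_1,\dots,b_d,a_j\}$. By a theorem of Elman and Lam \cite[Theorem~3.2]{EL}, Pfister forms with the same symbol are isometric. Hence $\varphi_j\simeq\langle\!\langle b_1,\dots,b_d\rangle\!\rangle\otimes\langle\!\langle a_j\rangle\!\rangle$ for every $j$.
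\end{proof}

\end{document}
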